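\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\zz}{\mathbf{Z}}
\newcommand{\rr}{\mathbf{R}}
\newcommand{\cc}{\mathbf{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Der}{\operatorname{Der}}

\begin{document}

\title{Knots Not Topologically Concordant to Alternating Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Friedl, Livingston and Zentner proved that the smooth concordance group has infinite rank modulo alternating knots. We prove the same for the topological concordance group. The torus knots $T_{p,q}$ with $1/p+1/q<1/2$ are linearly independent in the quotient, as are the members of an infinite family of algebraically slice knots. In particular, no alternating knot is topologically concordant to $T_{3,7}$.
\end{abstract}

\maketitle

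\section{Introduction}

Is every knot concordant to an alternating knot? In the smooth category a negative answer follows from the 2003 theorem of Ozsv\'ath and Szab\'o \cite{os} that the signature of an alternating knot determines its $\tau$--invariant. Friedl, Livingston and Zentner \cite{flz} later found a free subgroup of infinite rank in which no nontrivial class contains an alternating knot, and Aceto and Alfieri \cite{aa} studied the question for sums of torus knots.

These results depend on smooth invariants, and the examples of \cite{flz} are topologically slice. Restrictions of this kind can disappear when locally flat concordances are allowed. For instance, Borodzik and Feller \cite{bf} showed that every knot is topologically concordant to a strongly quasipositive knot. As far as we know, it has remained open whether every knot is topologically concordant to an alternating knot. We show that the answer is no. Let $\mathcal C$ be the topological concordance group, and let $\mathcal A$ be the subgroup of classes that contain an alternating knot.

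\begin{thm}\label{main}
The torus knots $T_{p,q}$ with $2\le p<q$ and $1/p+1/q<1/2$ are linearly independent in $\mathcal C/\mathcal A$. There is also an infinite family of algebraically slice knots that is linearly independent in $\mathcal C/\mathcal A$.
\end{thm}

Up to mirror image, the first statement covers all nonalternating torus knots except $T_{3,4}$ and $T_{3,5}$.

The plan of the proof resembles that of Livingston's work on amphicheiral knots \cite{li}. There a character taken from one eigenspace of a deck transformation is shown to extend over a 4--manifold. The character sees only one member of the family of knots, and the copies of that member contribute to a Casson--Gordon invariant with the same sign. Our analogue of the character is an algebraic curve of $SL_2(\cc)$ representations, which leaves the abelian representations at a chosen eigenvalue of the deck transformation of the infinite cyclic cover. The holonomy of the longitude plays the role of the Casson--Gordon invariant. The main step is to show that the curve extends over any locally flat concordance after passing to a branched cover of \emph{odd} degree. Odd degree forces $SL_2(\rr)$ representations to extend, and alternating knots do not have the representations that result.

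Several ideas are borrowed. Gordon \cite{go} used the extension of representations into compact groups over \emph{ribbon} concordances. Our count at an abelian representation is a finite dimensional analogue of the gauge theoretic argument of Fintushel and Stern \cite{fs}. The device of discarding a definite half of an isotropic system of equations appears in the work of Borisov and Joyce \cite{bj}.

\section{Alternating knots}

All concordances are locally flat. Such an annulus has a normal bundle \cite[Section 9.3]{fq}. Its exterior is a compact 4--manifold, and the inclusion of either knot exterior induces an isomorphism on homology. The meridians $\mu$ of the two knots are identified in the exterior, as are their longitudes $\lambda$.

We write $G(K)$ for the group of a knot $K$ and $\Delta_K$ for its Alexander polynomial. The concordance inverse $-K$ has the same group and meridian as $K$, and the inverse longitude. The group of a connected sum contains the groups of the summands. These share the meridian, and the longitude of the sum is the product of their longitudes. Sums and inverses of alternating knots are alternating, so $\mathcal A$ is a subgroup.

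We use $SL_2(\rr)$ in its conjugate form $SU(1,1)$. The next result is all that we need about alternating knots. It is a quantitative form of the maximum principle used by Boyer, Gordon and Watson \cite{bgw}; see \cite{dr} for closely related results on $SL_2(\rr)$ representations.

\begin{prop}\label{alt}
Suppose that $J$ has an alternating diagram with $N\ge1$ crossings. If $\phi\colon G(J)\to SU(1,1)$ satisfies $|\tr\phi(\mu)|\le 2^{-N}$, then $\phi$ has abelian image.
\end{prop}

\begin{proof}
Put $\epsilon=|\tr\phi(\mu)|$. The Wirtinger generator of the $i$th arc acts on the hyperbolic plane as a rotation about a point $P_i$, through an angle $\pm\beta$ with $\cos(\beta/2)=\epsilon/2$. Let $L$ be the diameter of the set $\{P_i\}$, and number the arcs so that $d(P_1,P_2)=L$. The function $f(P)=L-d(P_1,P)$ is concave and 1--Lipschitz, and it is nonnegative at every $P_i$.

Consider a crossing with overarc $j$ and underarcs $i$ and $k$. A rotation through $\pm\beta$ about $P_j$ carries $P_i$ to $P_k$. If $M$ is the midpoint of $P_i$ and $P_k$, then
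$$\tanh d(P_j,M)=(\epsilon/2)\tanh d(P_j,P_i).$$
Since $\tanh$ is concave on $[0,\infty)$, we have $d(P_j,M)\le\epsilon L/2$. Hence
$$f(P_i)+f(P_k)\le 2f(M)\le 2f(P_j)+\epsilon L .$$

Form a directed graph on the arcs, with edges from $j$ to $i$ and from $j$ to $k$ for each crossing. It is connected, since consecutive arcs have a common neighbor. Each arc has two ends and, because the diagram alternates, passes over exactly one crossing. So each vertex has two incoming and two outgoing edges, and the graph has a directed Euler circuit. In particular there is a directed path of length less than $N$ from arc $2$ to arc $1$. Starting from $f(P_2)=0$ and following this path gives
$$L=f(P_1)\le(2^{N-1}-1)\epsilon L.$$
Thus $L=0$. The image of $\phi$ lies in the stabilizer of a point, which is abelian.
\end{proof}

\section{A cup product result}

Let $\Gamma=F/\mathcal N$, where $F$ is free of finite rank and $\mathcal N$ is the normal closure of a finite set of relators. A representation $\alpha\colon\Gamma\to SO(3)$ makes $\mathfrak g=\mathfrak{so}(3)$ a $\Gamma$--module. Let $Z$ be the space of homomorphisms $v\colon\mathcal N\to\mathfrak g$ such that $v(fwf^{-1})=f\cdot v(w)$ for all $f\in F$. Such a $v$ is determined by its values on the relators. The five term exact sequence gives
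\begin{equation}\label{five}
0\to\Der(\Gamma,\mathfrak g)\to\Der(F,\mathfrak g)\to Z\to H^2(\Gamma;\mathfrak g)\to0,
\end{equation}
where $\Der$ denotes 1--cocycles. If $s\colon\Gamma\to F$ is a set theoretic section, the class $[v]$ is represented by
$$c(\gamma,\gamma')=v\big(s(\gamma)s(\gamma')s(\gamma\gamma')^{-1}\big).$$
Cup products of classes with coefficients in $\mathfrak g$ are formed with the trace pairing.

\begin{prop}\label{iso}
Let $\alpha_\nu\colon F\to SO(3)$ be homomorphisms converging to $\alpha$, and let $\epsilon_\nu$ be positive numbers converging to $0$. Suppose that
$$v(w)=\lim_{\nu\to\infty}(\alpha_\nu(w)-1)/\epsilon_\nu$$
exists for each relator $w$. Then it exists for all $w\in\mathcal N$ and defines an element $v\in Z$. Moreover, $\langle[v]\cup[v],\zeta\rangle=0$ for every $\zeta\in H_4(\Gamma;\rr)$.
\end{prop}

\begin{proof}
The first assertion follows by writing $w$ as a product of conjugates of relators and their inverses. For the second, we construct connections whose rescaled curvatures converge to a form representing $[v]$.

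View the bar construction of $\Gamma$ as a $\Delta$--complex, and represent $\zeta$ by a cycle in a finite subcomplex. Let $E$ be the flat $\rr^3$--bundle defined by $\alpha$. A simplex has barycentric coordinates $t_j$ and edge labels $\gamma_{ij}\in\Gamma$ for $i<j$. Its vertices determine parallel frames $e_j$ of $E$, with $e_j=e_i\alpha(\gamma_{ij})$. Put $g_{ij}=\alpha_\nu(s(\gamma_{ij}))$ for $i<j$, and put $g_{ji}=g_{ij}^{-1}$ and $g_{ii}=1$. Define
$$u_j=\sum_k t_k\,e_k\,g_{kj}.$$
Since $u_j\to e_j$, this is a frame for large $\nu$. Let $\nabla_j$ be the connection on the simplex for which $u_j$ is parallel, and let $\nabla=\sum_j t_j\nabla_j$.

The connections $\nabla$ are compatible with restriction to faces. So $\nabla$ differs from the flat connection by a piecewise smooth 1--form $A$ with values in $\operatorname{End}E$. Its curvature $\Omega_\nu$ satisfies
$$\tr(\Omega_\nu\wedge\Omega_\nu)=d\tr(A\wedge dA+\tfrac23A\wedge A\wedge A).$$
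By Stokes' theorem, $\int_\zeta\tr(\Omega_\nu\wedge\Omega_\nu)=0$.

Let $c_{kj}=\lim(g_{0k}g_{kj}g_{j0}-1)/\epsilon_\nu$. This is antisymmetric in $k$ and $j$, vanishes if either index is $0$, and equals $c(\gamma_{0k},\gamma_{kj})$ for $0<k<j$. We have
$$u_jg_{j0}-u_0=\sum_k t_k\,e_k\,g_{k0}\,(g_{0k}g_{kj}g_{j0}-1).$$
Hence $u_jg_{j0}=u_0(1+\epsilon_\nu b_j)$, where $b_j\to\sum_kt_kc_{kj}$ with all derivatives. In the frame $u_0$, the connection form of $\nabla$ is $-\epsilon_\nu\sum_jt_j\,db_j\,(1+\epsilon_\nu b_j)^{-1}$. It follows that $\Omega_\nu/\epsilon_\nu$ converges to the form given in the frame $e_0$ by
$$\Phi=2\sum_{k<j}c_{kj}\,dt_k\wedge dt_j .$$
This is a closed piecewise smooth form with values in the flat bundle with fiber $\mathfrak g$. Its integral over the 2--simplex $[\gamma|\gamma']$ is $c(\gamma,\gamma')$.

By the simplicial de Rham theorem, integration carries wedge products to cup products in cohomology \cite[Chapter 2]{du}. The chain homotopies in that theorem are natural, so it applies with flat coefficients. Thus $\langle[v]\cup[v],\zeta\rangle=\int_\zeta\tr(\Phi\wedge\Phi)=0$.
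\end{proof}

\section{Curves of representations}\label{curves}

Fix coprime positive integers $p$ and $q$ with $1/p+1/q<1/2$, and put
$$T=T_{p,q},\qquad \theta_0=\pi/p+\pi/q,\qquad \tau_0=2\cos\theta_0,\qquad \omega=e^{2i\theta_0}.$$
Then $\tau_0>0$. The number $\omega$ is a primitive $pq$th root of unity, and so is a simple root of
$$\Delta_T(t)=\frac{(t^{pq}-1)(t-1)}{(t^p-1)(t^q-1)}.$$

Let $H=\operatorname{diag}(i,-i)$. For the group of any knot or concordance, $\alpha$ will denote the abelian representation with $\alpha(\mu)=\exp(\theta_0H)$. Under $\alpha$ the module $\mathfrak g=\mathfrak{su}(2)\cong\mathfrak{so}(3)$ splits as $\rr\oplus\cc_\omega$. Here $\rr$ is the diagonal part, and $\mu$ acts on the off-diagonal part $\cc_\omega$ as multiplication by $\omega$.

Recall that $G(T)=\langle x,y\mid x^p=y^q\rangle$, and that $h=x^p$ is central. We have $\mu=x^ay^b$, where $aq+bp=1$, and $\lambda=h\mu^{-pq}$. Note that $\alpha(h)=\pm1$. Let $B=SO(2,\cc)$ be the curve of matrices
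$$R_z=\begin{pmatrix}\cos z&-\sin z\\ \sin z&\cos z\end{pmatrix},\qquad z\in\cc .$$
Define $\rho_z\colon G(T)\to SL_2(\cc)$ by $\rho_z(x)=\alpha(x)$ and $\rho_z(y)=R_z\alpha(y)R_z^{-1}$. Up to a common sign, $\alpha(x^a)=\exp(\pi H/p)$ and $\alpha(y^b)=\exp(\pi H/q)$. Therefore
\begin{equation}\label{trace}
\tr\rho_z(\mu)=\tau_0+4\sin\frac{\pi}{p}\,\sin\frac{\pi}{q}\,\sin^2z,
\qquad \rho_z(\lambda)=\pm\rho_z(\mu)^{-pq}.
\end{equation}
For real $z$ the matrix $R_z$ lies in $SU(2)$, and the trace is at least $\tau_0$. For imaginary $z$ it lies in $SU(1,1)$, and the trace takes every value less than $\tau_0$.

Now suppose that $T$ is concordant to a knot $K$. Double the concordance along $K$ to get a concordance from $T$ to $T$, and let $D$ be its exterior. Choose a presentation
$$\pi_1(D)=\langle x,y,g_1,\dots,g_n\mid r_1,\dots,r_m\rangle,$$
with $x$ and $y$ coming from the first copy of $T$. Let $F$ be the free group on these generators. Let $\Gamma$ be obtained by adding the relators $x^p$ and $y^q$. The adjoint representation of $\alpha$ factors through $\Gamma$.

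\begin{lemma}\label{cohom}
We have $H^1(\Gamma;\rr)=H^2(\Gamma;\rr)=0$. Let $e=\dim_\rr H^1(\Gamma;\cc_\omega)$. There is a class $\zeta\in H_4(\Gamma;\rr)$ such that the form $Q(v)=\langle v\cup v,\zeta\rangle$ is definite on a subspace of $H^2(\Gamma;\cc_\omega)$ of real codimension at most $e-2$.
\end{lemma}

\begin{proof}
Fill $D$ with a copy of $S^1\times D^2\times[0,1]$ along the slope $h=\mu^{pq}\lambda$. The result is a homology cobordism with fundamental group $\Gamma$. Each end is $pq$--surgery on $T$, which is a connected sum of lens spaces of orders $p$ and $q$ \cite{mo}. Attach a 3--handle along the connected sum sphere at each end. We obtain a 4--manifold $X$ bounded by four lens spaces, with
$$\pi_1(X)=\Gamma,\qquad H_1(X)=\zz_{pq},\qquad H_2(X)=0,\qquad \chi(X)=-2.$$
The first statement follows, since $H^2$ of the fundamental group injects into $H^2$ of a space.

Because $\omega$ has order $pq$, the system $\cc_\omega$ is nontrivial on each lens space. So $H^*(\partial X;\cc_\omega)=0$. Poincar\'e duality now shows that $H^1(X;\cc_\omega)$ and $H^3(X;\cc_\omega)$ both have real dimension $e$, and that the cup product form on
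$$V=H^2(X,\partial X;\cc_\omega)\cong H^2(X;\cc_\omega)$$
is nondegenerate. The groups in degrees $0$ and $4$ vanish, so $\dim_\rr V=2e-4$. Hence $V$ has a definite subspace of codimension at most $e-2$.

Form $\widehat X$ by attaching to each boundary component $L$ the mapping cylinder of $L\to K(\pi_1L,1)$. Finite groups have no higher homology or cohomology with coefficients in real vector spaces. Thus $H^2(\widehat X;\cc_\omega)\cong V$, and the fundamental class of $X$ defines a class in $H_4(\widehat X;\rr)$. Since $\pi_1(\widehat X)=\Gamma$, we may let $\zeta$ be its image in $H_4(\Gamma;\rr)$. The injection $H^2(\Gamma;\cc_\omega)\to V$ preserves the forms, and the lemma follows.
\end{proof}

Let $P=B\times SL_2(\cc)^n$. A point $u=(R_z,M_1,\dots,M_n)$ defines a homomorphism $\phi_u\colon F\to SL_2(\cc)$ that agrees with $\rho_z$ on $x$ and $y$ and sends $g_i$ to $M_i$. Let $o$ be the point with $R_z=1$ and $\phi_o=\alpha$.

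The two commuting involutions
$$\iota(M)=HMH^{-1},\qquad \sigma(M)=(\overline M^{\,t})^{-1}$$
act on each factor of $P$, and act on $\phi_u$ by composition. The subgroups of $SL_2(\cc)$ fixed by $\iota$, $\sigma$ and $\iota\sigma$ are the diagonal group, $SU(2)$ and $SU(1,1)$, respectively. The $+1$ and $-1$ eigenspaces of $\iota$ on $T_oP$ have dimensions $n$ and $2n+1$. A regular function $f$ on $P$ is \emph{even} or \emph{odd} if $f\circ\iota$ equals $f$ or $-f$, and it is \emph{real} if $f\circ\sigma=\bar f$.

\begin{lemma}\label{eqns}
There are $n$ real even functions and $2n$ real odd functions on $P$, all vanishing at $o$, with the following properties.
\begin{enumerate}
\item The even functions have independent differentials at $o$.
\item If $u$ is fixed by $\sigma$, is sufficiently near $o$, and is a zero of all $3n$ functions, then $\phi_u$ factors through $\pi_1(D)$.
\end{enumerate}
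\end{lemma}

\begin{proof}
Apply (\ref{five}) to $\Gamma$. Let $Z'$ be the subspace of $Z$ consisting of the elements that vanish on $x^p$ and $y^q$. Evaluation on the $r_j$ embeds $Z'$ in $\mathfrak g^m$. It splits as $Z_+\oplus Z_-$, with $Z_+\subset\rr^m$ and $Z_-\subset\cc_\omega^m$.

By Lemma \ref{cohom}, restriction identifies $Z_+$ with the $n$--dimensional space of homomorphisms $F\to\rr$ that vanish on $x$ and $y$. Choose $n$ linear forms on $\rr^m$ whose common kernel meets $Z_+$ trivially.

The spaces $\Der(F,\cc_\omega)$ and $\Der(\Gamma,\cc_\omega)$ have real dimensions $2n+4$ and $e+2$. So the kernel of $Z_-\to H^2(\Gamma;\cc_\omega)$ has dimension at most $2n+2-e$. By Lemma \ref{cohom}, the form $Q([v])$ is definite on a subspace of $Z_-$ of codimension at most
$$(2n+2-e)+(e-2)=2n.$$
Choose $2n$ real linear forms on $\cc_\omega^m$ whose common kernel meets $Z_-$ in this subspace.

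Let $\delta(u)\in\mathfrak{sl}_2(\cc)^m$ be the list of traceless parts of the matrices $\phi_u(r_j)$. Extend the $3n$ linear forms to $\mathfrak g^m$ by projection, complexify them, and compose them with $\delta$. This gives $n$ real even functions and $2n$ real odd functions. The derivative of $\delta$ carries the $+1$ eigenspace of $T_oP$ isomorphically onto $Z_+\otimes\cc$, which proves (1).

Near $o$, the map $\phi_u$ factors through $\pi_1(D)$ exactly when $\delta(u)=0$. If (2) fails, there are $\sigma$--fixed common zeros $u_\nu\to o$ with $\epsilon_\nu=|\delta(u_\nu)|>0$. After passing to a subsequence, $\delta(u_\nu)/\epsilon_\nu$ converges to a unit vector $v\in\mathfrak g^m$ that is killed by all $3n$ linear forms. The adjoint representations of the $\phi_{u_\nu}$ send $x^p$ and $y^q$ to the identity. Proposition \ref{iso} therefore shows that $v\in Z'$ and $\langle[v]\cup[v],\zeta\rangle=0$. By our choices, $v$ lies in the definite subspace of $Z_-$. Hence $v=0$, a contradiction.
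\end{proof}

\begin{thm}\label{extend}
If $K$ is concordant to $T$, there is an algebraic family of representations $\phi_u\colon G(K)\to SL_2(\cc)$, parametrized by an irreducible complex affine curve $C$, with the following properties.
\begin{enumerate}
\item $\phi_u(\lambda)=\pm\phi_u(\mu)^{-pq}$ for all $u\in C$.
\item There is a nonconstant real analytic path in $C$ that starts at a point where $\phi_u=\alpha$, and along which $\phi_u$ has image in $SU(2)$ and $\tr\phi_u(\mu)\ge\tau_0$.
\item For all but finitely many real $\tau<\tau_0$, some $\phi_u$ has image in $SU(1,1)$ and satisfies $\tr\phi_u(\mu)=\tau$.
\end{enumerate}
\end{thm}

\begin{proof}
The zero set of the even functions of Lemma \ref{eqns} is smooth at $o$. Let $Y$ be its irreducible component through $o$. Then $Y$ is invariant under $\iota$ and $\sigma$, it has dimension $2n+1$, and $\iota$ acts on $T_oY$ as $-1$. Apply Theorem \ref{bu} of the appendix to the $2n$ odd functions. We obtain an invariant irreducible curve $C$ on which all $3n$ functions vanish, such that an odd number of its branches at $o$ are fixed by both $\iota$ and $\sigma$.

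A branch fixed by $\sigma$ contains a nonconstant analytic path of $\sigma$--fixed points starting at $o$. By Lemma \ref{eqns}, the equations $\phi_u(r_j)=1$ hold on this path near $o$. They therefore hold on all of $C$. Composing with $G(K)\to\pi_1(D)$ gives the family. Statements (1) and (2) follow from (\ref{trace}).

We claim that the projection $C\to B$ has odd degree. Let $\widetilde C$ be the smooth projective model of $C$. The fixed set $S$ of $\sigma$ on $\widetilde C$ is a closed 1--manifold. All but finitely many points of $S$ map into the compact set $SO(2)\times SU(2)^n$. So the coordinate functions have no poles on $S$, and all of $S$ maps to $C$.

Let $S_0$ be the set of points of $S$ that are fixed by $\iota$ and lie over $1\in B$. Such a point gives a diagonal representation of $\pi_1(D)$ that agrees with $\alpha$ on $\mu$. Since $\mu$ generates $H_1(D)$, the point lies over $o$. Thus $S_0$ is the set of branches at $o$ fixed by both involutions, and it has odd cardinality.

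If the projection were constant, $S_0$ would be the whole fixed set of $\iota$ on $S$. But an involution of a closed 1--manifold with finitely many fixed points has an even number of them. So the projection is nonconstant. Its degree is the sum of the ramification indices at the points of $\widetilde C$ over $1\in B$. Nontrivial orbits of the group $\langle\iota,\sigma\rangle$ contribute even amounts to this sum. At a point of $S_0$, the index is the order of vanishing of the odd function $\sin z$. This order is odd, because $\iota$ negates a local parameter there. The claim follows.

All but finitely many fibers of $C\to B$ thus have an odd number of points. For imaginary $z$, the involution $\iota\sigma$ preserves the fiber over $R_z$. If that fiber has odd cardinality, it contains a fixed point, which is a representation into $SU(1,1)$. Now (\ref{trace}) gives (3).
\end{proof}

\section{A torus knot of infinite order modulo alternating knots}

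We keep $T$, $\alpha$ and $\tau_0$ as in Section \ref{curves}. Call a knot $K$ \emph{inert for $T$} if it has the following property. Whenever $\phi_t\colon G(K)\to SU(2)$ is a real analytic path of representations with $\phi_0=\alpha$ and $\tr\phi_t(\mu)\ge\tau_0$ for small $t\ge0$, every $\phi_t$ has abelian image. If $K$ is inert for $T$, so is $-K$.

\begin{thm}\label{order}
Let $K_1,\dots,K_r$ be inert for $T$, where $r\ge0$, and let $n\ne0$. Then $nT\# K_1\#\cdots\# K_r$ is not concordant to an alternating knot. In particular, $T$ has infinite order in $\mathcal C/\mathcal A$.
\end{thm}

\begin{proof}
Taking inverses if necessary, assume that $n>0$. If the sum is concordant to an alternating knot $J$, then $T$ is concordant to
$$K=J\#(n-1)(-T)\#(-K_1)\#\cdots\#(-K_r).$$
Take the family given by Theorem \ref{extend}, and let $\phi_t$ be the path in part (2). We evaluate $\phi_t$ on the longitude of each summand.

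Since $\tau_0>0$, part (3) and Proposition \ref{alt} show that $\phi_u$ is abelian on $G(J)$ for infinitely many $u\in C$. It is then abelian on $G(J)$ for all $u$, because $C$ is irreducible. So $\phi_t$ kills the longitude of $J$. It also kills the longitude of each $-K_i$, since these knots are inert.

On a copy of $-T$, either $\phi_t$ is abelian for all $t$ and kills the longitude, or it is irreducible for all small $t>0$. In the second case it sends the central element $h$ to $\pm1$, and so sends the longitude $h^{-1}\mu^{pq}$ to $\pm\phi_t(\mu)^{pq}$.

It follows that $\phi_t(\lambda)=\pm\phi_t(\mu)^{jpq}$ for some $j\ge0$. Comparing with part (1) gives
$$\phi_t(\mu)^{(j+1)pq}=\pm1 .$$
Hence the trace of $\mu$ is constant along the path, and therefore on $C$. This contradicts part (3).
\end{proof}

\noindent{\bf Remarks}\quad Only the homology of the concordance exterior was used. The theorem therefore holds for locally flat concordances in any integral homology cobordism from $S^3$ to itself. For $T_{3,4}$ and $T_{3,5}$ one has $\tau_0<0$, and the argument gives no information. We do not know whether these two knots lie in $\mathcal A$.

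\section{Proof of Theorem \ref{main}}

\noindent{\bf Independence of the Torus Knots}

\begin{lemma}\label{torus}
A nontrivial torus knot $T_{p',q'}$ is inert for $T=T_{p,q}$ if $p'q'<pq$, or if $p'q'=pq$ and $p'+q'>p+q$.
\end{lemma}

\begin{proof}
Suppose that it is not inert, and let $\phi_t$ be a path showing this. Then $\phi_t$ is irreducible for small $t>0$, so it sends the center to $\pm1$. Letting $t\to0$ gives $\omega^{p'q'}=1$. Thus $pq$ divides $p'q'$, which settles the first case.

The meridian is a product of two elements that generate the group modulo its center and have orders $p'$ and $q'$ in that quotient. Their images under $\phi_t$ have finite order, so they have constant traces $2\cos\beta_1$ and $2\cos\beta_2$. Here $\beta_1$ is a multiple of $\pi/p'$ and $\beta_2$ is a multiple of $\pi/q'$. By irreducibility we may take both in $(0,\pi)$. If $\psi(t)\in[0,\pi]$ is the angle between the two axes, then
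$$\tr\phi_t(\mu)=2\cos\beta_1\cos\beta_2-2\sin\beta_1\sin\beta_2\cos\psi(t).$$
We have $\psi(0)\in\{0,\pi\}$, while $0<\psi(t)<\pi$ for small $t>0$. The condition on the trace forces $\psi(0)=0$. So $\theta_0$ equals either $\beta_1+\beta_2$ or $(\pi-\beta_1)+(\pi-\beta_2)$. In both cases $1/p+1/q\ge1/p'+1/q'$. If $p'q'=pq$, this says that $p+q\ge p'+q'$.
\end{proof}

Consider a nontrivial linear combination of the torus knots in Theorem \ref{main}. Among the knots that occur, take those with $pq$ largest, and among these let $T$ be the one with $p+q$ smallest. All the others are inert for $T$ by Lemma \ref{torus}. By Theorem \ref{order}, the combination is not in $\mathcal A$.

\medskip
\noindent{\bf Algebraically Slice Examples}

We will construct a knot that has the Seifert form of $T$ and is inert for $T$. We begin with a standard calculation relating deformations of $\alpha$ to the Alexander module; compare \cite{fk}.

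Let $\phi_t\colon G(K)\to SU(2)$ be an analytic path of representations, not all abelian, with $\phi_0=\alpha$. After conjugating by an analytic path, we can write
$$\phi_t(\mu)=\exp(\theta(t)H),\qquad
\phi_t(g)=\begin{pmatrix}A_t(g)&B_t(g)\\-\overline{B_t(g)}&\overline{A_t(g)}\end{pmatrix}.$$
Let $k\ge1$ be the least order of vanishing at $t=0$ of the functions $B_t(g)$, and put $w_t=t^{-k}A_tB_t$. Then $w_t(\mu)=0$ and $w_0\neq0$.

\begin{lemma}\label{normal}
Modulo $t^{2k}$, the function $A_t$ is a homomorphism, $w_t$ is a cocycle for the action in which $\mu$ multiplies by $e^{2i\theta(t)}$, and $\Delta_K(e^{2i\theta(t)})\equiv0$. Consequently, a knot with $\Delta_K(\omega)\ne0$ is inert for $T$. If $\omega$ is a simple root of $\Delta_K$, then $\theta(t)\equiv\theta_0$ modulo $t^{2k}$.
\end{lemma}

\begin{proof}
The statements about $A_t$ and $w_t$ follow by multiplying matrices. Restricted to the commutator subgroup, $w_t$ gives a module homomorphism from the Alexander module to $\cc[t]/(t^{2k})$. Its image contains a unit, since $w_t(\mu)=0$ and $w_0\ne0$. The polynomial $\Delta_K$ annihilates the Alexander module, and the remaining statements follow.
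\end{proof}

\begin{prop}\label{twin}
There is a knot $T^*$ that has a Seifert matrix in common with $T$ and is inert for $T$.
\end{prop}

\begin{proof}
Conjugate the path $\rho_z$, for real $z$, so that the meridian is diagonal. By (\ref{trace}),
$$\rho_z(\mu)=\exp(\theta_T(z)H),\qquad \theta_T(z)=\theta_0-\kappa z^2+O(z^3),\qquad\kappa>0 .$$
Lemma \ref{normal} shows that $k=1$ for this path. Let $w\colon G(T)\to\cc_\omega$ be its cocycle at $z=0$. Since $\omega$ is a simple root, every cocycle $G(T)\to\cc_\omega$ that vanishes on $\mu$ is a complex multiple of $w$.

Choose $a_1$ in the commutator subgroup with $w(a_1)\ne0$, and let $a_2=\mu a_1\mu^{-1}$. The first order terms of $\rho_z(a_1)$ and $\rho_z(a_2)$ are the off-diagonal elements $w(a_1)$ and $\omega w(a_1)$ of $\mathfrak{su}(2)$. As $\omega$ is not real, their bracket is $cH$ for a real number $c\ne0$. Thus
\begin{equation}\label{comm}
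\rho_z([a_1,a_2])=1+cz^2H+O(z^3).
\end{equation}

Let $\Sigma$ be the fiber surface of $T$, viewed as a disk with bands. The group $\pi_1(S^3-\Sigma)$ is the commutator subgroup of $G(T)$, and it is generated by conjugates of the meridians of the bands. Take a standard punctured torus, with unknotted boundary, in a ball disjoint from $\Sigma$. By finger moves of its two bands across the bands of $\Sigma$, arrange that their cores represent $a_1$ and $a_2$. The resulting surface is disjoint from $\Sigma$, and its boundary $\gamma$ is still unknotted in $S^3$.

Let $K_N\subset S^3$ be the image of $T$ after $1/N$--surgery on $\gamma$. Every curve on $\Sigma$ has linking number zero with $\gamma$, so the Seifert matrix is unchanged. Let $\Pi$ be the group of the link $T\cup\gamma$, and let $\mu_\gamma$ and $\lambda_\gamma$ be the meridian and longitude of $\gamma$. Then $G(T)$ and $G(K_N)$ are the quotients of $\Pi$ by $\mu_\gamma$ and by $\mu_\gamma\lambda_\gamma^N$. In $\Pi$, both $\lambda$ and $\lambda_\gamma$ are products of commutators of loops that have linking number zero with $T$.

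Let $\phi_t$ be any analytic path of $SU(2)$ representations of $G(K_N)$, not all abelian, with $\phi_0=\alpha$. Normalize it as in Lemma \ref{normal}, and regard it as a path of representations of $\Pi$. Modulo $t^{2k}$, the cocycle $w_t$ vanishes on $\lambda_\gamma$, and hence on $\mu_\gamma$. It therefore descends to $G(T)$, and $w_t\equiv f(t)w$ with $f(0)\ne0$. After conjugating by diagonal matrices we may assume that $f$ is real and positive. Put $z=t^kf(t)$. Then $\phi_t\equiv\rho_z$ modulo $z^2$ on all of $\Pi$, where congruences are taken in $\cc[[t]]$.

Define
$$\xi(g)=z^{-2}\big(\phi_t(g)\rho_z(g)^{-1}-1\big),\qquad
\eta(g)=\frac{\partial\rho_z(g)}{\partial z}\,\rho_z(g)^{-1}.$$
Modulo $z^2$, both are matrix valued cocycles on $\Pi$ for conjugation by $\rho_z$. Put $\beta=(\theta(t)-\theta_T(z))/z^2$. From (\ref{trace}) and (\ref{comm}) we have, modulo $z^2$,
\begin{gather*}
\xi(\mu)\equiv\beta H,\qquad \eta(\mu)\equiv-2\kappa zH,\qquad \eta(\lambda)\equiv2pq\kappa zH,\\
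\eta(\mu_\gamma)=0,\qquad \eta(\lambda_\gamma)\equiv2czH .
\end{gather*}
If two matrices are congruent to $1$ modulo $z$, their values modulo $z^2$ determine their commutator modulo $z^3$. So $\phi_t$ and $\rho_z$ agree modulo $z^3$ on $\lambda$ and on $\lambda_\gamma$. Since $\phi_t(\mu_\gamma)=\phi_t(\lambda_\gamma)^{-N}$, we obtain, modulo $z$,
$$\xi(\lambda)\equiv0,\qquad \xi(\mu_\gamma)\equiv-NcH .$$

The class $\tr(\xi\cup\eta)$ evaluates to zero on the total boundary of the link exterior. On a torus with generators $g$ and $g'$, its value is $\tr(\xi(g)\,g\eta(g'))-\tr(\xi(g')\,g'\eta(g))$. Adding the contributions of the two tori gives
$$(pq\kappa\beta\mp Nc^2)\,z\equiv0\pmod{z^2},$$
where the sign depends only on orientation conventions. Therefore
$$\theta(t)=\theta_0+\Big(-\kappa\pm\frac{Nc^2}{pq\kappa}\Big)z^2+O(z^3).$$
The constants $\kappa$ and $c$ depend neither on $N$ nor on the path. Choose $N$ so that the coefficient of $z^2$ is positive. Then every such path has $\tr\phi_t(\mu)<\tau_0$ for small $t>0$. Hence $T^*=K_N$ is inert for $T$.
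\end{proof}

For each prime $q\ge7$, the knot $T_{3,q}\#-T_{3,q}^*$ is algebraically slice. Consider a linear combination of these knots, and fix a $q$ with nonzero coefficient. The knot $T_{3,q}^*$ is inert for $T_{3,q}$ by construction. For a prime $q'\neq q$ in the family, the roots of the Alexander polynomial of $T_{3,q'}$ and $T^*_{3,q'}$ all have order $3q'$. These knots are then inert for $T_{3,q}$ by Lemma \ref{normal}. By Theorem \ref{order}, the combination is not in $\mathcal A$. This proves the second statement of Theorem \ref{main}.

\appendix
\section{Common zeros of odd functions}

We prove a local version of the algebraic Borsuk--Ulam theorem; for the classical version see \cite{ap}.

Let $Y$ be an irreducible complex affine variety with a regular involution $\iota$ and a real structure $\sigma$ that commutes with $\iota$. Let $o$ be a smooth point fixed by both, and suppose that $\iota$ acts on $T_oY$ as $-1$. Real functions and odd functions are defined as in Section \ref{curves}. A \emph{branch} of a curve at $o$ is a point of its normalization lying over $o$.

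The hypothesis on $T_oY$ has two consequences. First, $o$ is an isolated fixed point of $\iota$. So $\iota$ negates a local parameter on any branch that it fixes, and an odd function that is not identically zero on such a branch vanishes there to odd order. Second, the real odd functions generate the maximal ideal of the local ring at $o$. So, given finitely many irreducible subvarieties of positive dimension through $o$, there is a real odd function that vanishes identically on none of them.

Let $S\subset Y$ be an irreducible subvariety of dimension $d\geq1$ through $o$. A \emph{system} for $S$ is a list $h_1,\dots,h_d$ of real odd functions for which $o$ is an isolated common zero on $S$. Write $e(h_1,\dots,h_d;S)$ for their intersection multiplicity at $o$. We use the following standard properties \cite[Sections 1.2, 2.4 and 7.1]{fu}. The multiplicity is symmetric in the $h_i$. For a curve, it is the sum of the orders of $h_1$ on the branches at $o$. For $d\ge2$,
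\begin{equation}\label{assoc}
e(h_1,\dots,h_d;S)=\sum_{S'}\operatorname{ord}_{S'}(h_1)\,e(h_2,\dots,h_d;S'),
\end{equation}
where $S'$ runs over the components through $o$ of $S\cap\{h_1=0\}$.

\begin{lemma}\label{parity}
If $S$ is invariant under $\iota$, the parity of $e(h_1,\dots,h_d;S)$ does not depend on the system. For a curve, it is the parity of the number of branches at $o$ fixed by $\iota$.
\end{lemma}

\begin{proof}
By (\ref{assoc}), the multiplicity is a weighted sum of the orders of $h_d$ on the branches of the 1--cycle cut out by $h_1,\dots,h_{d-1}$. This cycle is invariant under $\iota$. Branches that are interchanged contribute equally, and the order on a fixed branch is odd. So, modulo 2, the multiplicity is the weighted number of fixed branches, which does not involve $h_d$. By symmetry, changing any one member of a system preserves the parity.

Given systems $(h_i)$ and $(h_i')$, choose a real odd function $l_1$ that vanishes identically on none of the curves through $o$ cut out by $h_2,\dots,h_d$ or by $h_2',\dots,h_d'$. It can replace both $h_1$ and $h_1'$. Repeating this in each position makes the two systems equal.
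\end{proof}

\begin{thm}\label{bu}
Suppose that $\dim Y=N+1$ and that $f_1,\dots,f_N$ are real odd functions on $Y$. Their common zero set contains an irreducible curve, invariant under $\iota$ and $\sigma$, that has an odd number of branches at $o$ fixed by both.
\end{thm}

\begin{proof}
Call an irreducible subvariety through $o$ \emph{good} if it is invariant under both involutions and its parity in Lemma \ref{parity} is odd. The variety $Y$ is good, since it has a system consisting of local coordinates.

Let $S$ be good of dimension at least 2, and let $f$ be a real odd function. We claim that $f$ vanishes on a good subvariety of codimension one in $S$. Let $h_1=f$ if $f$ is not identically zero on $S$. Otherwise let $h_1$ be any real odd function that is not identically zero on $S$. Extend $h_1$ to a system. The group $\langle\iota,\sigma\rangle$ permutes the components $S'$ in (\ref{assoc}) and preserves the corresponding terms. Its nontrivial orbits have even size. Since the sum is odd, some invariant $S'$ contributes an odd term. This $S'$ is good, and $f$ vanishes on it.

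Applying the claim to $f_1,\dots,f_N$ in turn gives a good curve on which they all vanish. By Lemma \ref{parity}, it has an odd number of branches at $o$ fixed by $\iota$. The involution $\sigma$ permutes these branches, and so it fixes an odd number of them.
\end{proof}

\end{document}
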